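\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\C{{\mathbb C}}
\def\P{{\mathbb P}} \def\K{{\mathbb K}}
\def\bC{{\mathbf C}} \def\bF{{\mathbf F}}
\def\A{{\mathcal A}} \def\D{{\mathcal D}} \def\E{{\mathcal E}}
\def\F{{\mathcal F}} \def\cH{{\mathcal H}} \def\cL{{\mathcal L}}
\def\M{{\mathcal M}} \def\N{{\mathcal N}} \def\cO{{\mathcal O}}
\def\T{{\mathcal T}} \def\U{{\mathcal U}} \def\V{{\mathcal V}}
\def\g{{\mathfrak g}} \def\m{{\mathfrak m}} \def\p{{\mathfrak p}}
\def\e{{\epsilon}} \def\w{{\omega}}
\def\Mbar{\overline{\M}} \def\Qbar{\overline{\Q}} \def\Zbar{\overline{\Z}}
\def\geo{{\mathrm{geo}}} \def\dR{{\mathrm{dR}}} \def\et{{\mathrm{et}}}
\def\Sp{{\mathrm{Sp}}} \def\GSp{{\mathrm{GSp}}} \def\Fl{{\mathrm{Fl}}}
\newcommand\Sym{\operatorname{Sym}} \newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}} \newcommand\Der{\operatorname{Der}}
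\newcommand\Out{\operatorname{Out}} \newcommand\Spec{\operatorname{Spec}}
\newcommand\dist{\operatorname{dist}} \newcommand\pr{\operatorname{pr}}
\newcommand\trdeg{\operatorname{trdeg}} \newcommand\Lie{\operatorname{Lie}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A Manin--Mumford theorem for the $\ell$-adic Ceresa class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper shows that, in large genus, the curves whose Ceresa cycle $C-C^-$ has torsion class in $\ell$-adic Galois cohomology lie in a proper subvariety of the moduli space. Away from that subvariety, a Galois group that is large on the homology of a curve is therefore large on its whole unipotent fundamental group.

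Let $C$ be a smooth projective curve of genus $g\ge3$ over a field $K$ of characteristic zero. Put
$$
H=H^1_\et(C\otimes\overline K,\Q_\ell(1)),\qquad V=(\Lambda^3H)(-1)/H .
$$
The Ceresa cycle has an Abel--Jacobi class $\nu_\ell(C)\in H^1(G_K,V)$. As the coefficients are rational, it vanishes exactly when the integral class is torsion. Its vanishing is unaffected by finite extensions of $K$.

Suppose that the cyclotomic character of $G_K$ has infinite image. Consider the Zariski closure of $G_K$ in the outer automorphism group of the $\ell$-adic unipotent fundamental group of $C$. Hain and Matsumoto \cite[Thm.~2]{HM} proved that it contains the image of the mapping class group if and only if $\rho^1_C:G_K\to\GSp(H)$ is Zariski dense and $\nu_\ell(C)\neq0$. Their theorem leaves open which curves satisfy the second condition. One expects the exceptions not to be Zariski dense in $\M_g$. Over number fields, one also expects them not to depend on $\ell$.

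Say that a subvariety of $\M_g$ has {\em full monodromy} if its geometric fundamental group is Zariski dense in $\Sp(H)\ltimes V$, acting on the two-step nilpotent fundamental group of a fiber. By Johnson's work \cite{Jo}, $\M_g$ has full monodromy. Our main result concerns curves over $\ell$-adic fields.

\begin{bigtheorem}\label{th:main}
There is an integer $g_0$ such that the following holds for all $g\ge g_0$ and all primes $\ell$. If $T$ is an irreducible subvariety of $\M_g\otimes\Qbar_\ell$ with full monodromy, then the points of $T(\Qbar_\ell)$ at which $\nu_\ell$ vanishes are not Zariski dense in $T$.
\end{bigtheorem}

No condition is placed on the reduction of the curves, or on the degree or ramification of their fields of definition. The theorem has two global consequences.

\begin{bigtheorem}\label{th:open}
For $g\ge g_0$ and each $\ell$, there is a dense open subset $U_\ell$ of $\M_g\otimes\Q$ such that $\nu_\ell(C)\ne0$ for every finitely generated field $K$ and every $C\in U_\ell(K)$. For these curves, the Zariski closure of the Galois action on the unipotent fundamental group contains the mapping class group if and only if $\rho_C^1$ is Zariski dense.
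\end{bigtheorem}

\begin{bigtheorem}\label{th:indep}
Fix $g\ge g_0$ and $\ell$. With finitely many exceptions in $\M_g(\Qbar)$, the following holds for every curve $C$ of genus $g$ over a number field with $\rho^1_C$ Zariski dense. If $\nu_\ell(C)=0$, then $\nu_{\ell'}(C)=0$ for every prime $\ell'$, and the complex Ceresa normal function takes a torsion value at $C$.
\end{bigtheorem}

The main step is a general theorem on $F$-isocrystals. Its terms are defined in Section~\ref{sec:prelim}. A {\em Frobenius line} is a sub-$(\phi,N)$-module of rank one of a fiber, such as the line spanned by a Tate class.

\begin{bigtheorem}\label{th:limit}
Let $\E$ be a crystal of geometric origin on a chart $S$. Let $(x,\w)$ be a limit of Frobenius lines $\w_i\subset\E_{x_i}$, and suppose that $x$ lies neither in the boundary nor in $S(\C_\ell)$. Let $Y\subset S$ and $W\subset\P(\E)$ be the Zariski closures over $\Q_\ell$ of $x$ and of $(x,\w)$.

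Then, over some extension field, there are a generic point $(x',\w')$ of $W$ and an irreducible subvariety $Y'\subset Y$ of positive dimension through $x'$ with the following property. If $M\subset\mathrm{GL}(\E_{x'})$ is the connected algebraic monodromy group of $Y'$, then $\{\gamma\in M:\gamma\w'\in W\}$ has codimension at most $\dim Y'$ at the identity.
\end{bigtheorem}

\begin{remark}
We compare these results with earlier ones.
\begin{enumerate}
\item[(a)] The closest work is that of Gao and Zhang \cite{GZ}. For all $g\ge3$, their height inequality shows that an open subset of $\M_g$ contains only finitely many curves of bounded degree whose Ceresa cycle is torsion in the Chow group. Hain \cite{Ha} and Kerr--Tayou \cite{KT} control the positive dimensional components of the complex torsion locus. These results do not bound the zeros of $\nu_\ell$, since the $\ell$-adic Abel--Jacobi map is not known to be injective.

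\item[(b)] For $\nu_\ell$ itself, Cadoret and Tamagawa \cite{CT} give finiteness for points of bounded degree in one-parameter families. Shnidman and Sweeting \cite{SS} prove non-vanishing for 100\% of the curves in certain families. The class does vanish for some non-hyperelliptic curves \cite{BLLS}.

\item[(c)] Theorem~\ref{th:main} is an analogue of the relative Manin--Mumford theorem of Masser--Zannier \cite{MZ} and Gao--Habegger \cite{GH}. The proof uses no heights. Theorem~\ref{th:limit} replaces the point counting in the Pila--Zannier method \cite{PZ}.

\item[(d)] Local approaches to unlikely intersections are due to Buium \cite{Bu}, Scanlon \cite{Sc} and Dogra--Saha \cite{DS}, among others. We apply Ax--Schanuel to $p$-adic periods as Lawrence and Venkatesh do \cite{LV}. Tangent spaces given by bundles on the Fargues--Fontaine curve appear in the work of Howe and Klevdal \cite{HK}. The principle that positive slopes force algebraic leaves comes from Bogomolov--McQuillan \cite{BM} and Bost \cite{Bo}.

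\item[(e)] We expect Theorem~\ref{th:main} to hold for all $g\ge3$, but our dimension counts need $g$ to be large. We have not computed $g_0$. The exceptional sets may depend on $\ell$, and the proof does not determine them.
\end{enumerate}
\end{remark}

Theorem~\ref{th:limit} is proved in Section~\ref{sec:limit}. To deduce Theorem~\ref{th:main}, we take the limit of a Zariski dense sequence of zeros of $\nu_\ell$. Near the limit, much of the unipotent monodromy disappears. This gives rigid analytic equations for the zeros, and there are too many of them.

\section{Notation, Conventions and Preliminaries}\label{sec:prelim}

From now on we write $p$ for $\ell$.

\subsection{Limits}\label{sec:ultra}

Limits, and the phrase ``almost all $i$'', refer to a fixed non-principal ultrafilter on the positive integers. The {\em ultraproduct} of a sequence of complete valued fields is the field of bounded sequences modulo null sequences. Let $\bC$ be the ultrapower of $\C_p$. Its tilt $\bC^\flat$ is the ultrapower of $\C_p^\flat$.

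Call a complete algebraically closed extension of $\C_p^\flat$ {\em small} if it has a countable dense subset. The field $\bC^\flat$ is algebraically closed and spherically complete, with value group $\mathbb R$ and uncountable residue field. Hence every small extension of a small subfield of $\bC^\flat$ embeds in $\bC^\flat$ over that subfield.

Two points of a $\Q_p$-variety with values in complete fields are {\em conjugate} if they define the same point of its Berkovich space. A field-valued point is {\em generic} if it lies over the generic point of the variety.

\subsection{Crystals}\label{sec:crystals}

A {\em chart} is a scheme $S=\Spec R$, \'etale over $\Z_p[t_1,\dots,t_n]$. Its boundary is the divisor $t_1\cdots t_n=0$. Points of $S$ with values in valued fields are taken to be integral, and $|x-x'|=\sup_{f\in R}|f(x)-f(x')|$.

A {\em crystal} is a vector bundle $\E$ on $S\otimes\Q_p$ with an integrable logarithmic connection with nilpotent residues, together with a horizontal Frobenius structure over the $p$-adic completion. We use the Frobenius lift $t_j\mapsto t_j^p$. Coordinates and norms on $\E$ refer to a fixed embedding as a summand of a free module. We say that $\E$ has {\em geometric origin} if its connection underlies an admissible variation of integral mixed Hodge structure. By Deligne's semisimplicity theorem, the radical of its connected monodromy group on any subvariety is then unipotent.

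By Dwork's trick (cf.\ \cite{Ke1}), the restriction of $\E$ to a residue polydisc has the form $D\otimes\cO$. Here $(D,\phi)$ is an isocrystal, the connection is $d+\sum N_j\,d\log t_j$, the sum is over the $t_j$ that vanish at the center, and $N_j\phi=p\phi N_j$. For a point $x\in S(\Zbar_p)$ of the polydisc that is not in the boundary, put
$$
N=\sum v(t_j(x))N_j,\qquad
\iota_x=\exp\Big(-\sum N_j\log t_j(x)\Big):D\to\E_x,
$$
where $v(p)=1$ and $\log p=0$. Let $\varphi=\phi^f$ be the linear Frobenius, where $p^f$ is the order of the residue field of the center. We let $\varphi$ and $N$ act on $\E_x$ through $\iota_x$. Parallel transport to a point $x'$ of the polydisc with all $|t_j(x')/t_j(x)-1|<1$ respects these structures.

A {\em Frobenius line} at $x$ is the image under $\iota_x$ of a $\phi$-stable line in $D\otimes\breve\Q_p$ that is killed by $N$. Here $\breve\Q_p=W(\overline{\mathbb F}_p)[1/p]$.

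\subsection{The Fargues--Fontaine curve}\label{sec:FF}

Our reference is \cite{FF}. Let $\bF$ be a complete algebraically closed extension of $\C_p^\flat$. The ring $B(\bF)$ is the completion of the ring of sums $\sum_{j\gg-\infty}[a_j]p^j$, with $a_j\in\bF$ bounded, for the norms
$$
\Big|\sum[a_j]p^j\Big|_\rho=\max_j|a_j|^\rho p^{-j},\qquad\rho>0 .
$$
A $\phi$-module over $B(\bF)$ defines a vector bundle $\V$ on the curve $X_\bF$. The sections of $\V(a)$ are the solutions of $\phi b=p^ab$. Put $\|b\|=\max_{1\le\rho\le p}|b|_\rho$. The Frobenius equation bounds each $|b|_\rho$ by a multiple of $\|b\|$.

Every line bundle on $X_\bF$ is some $\cO(a)$. Bundles have Harder--Narasimhan filtrations, and slopes add under tensor products. A bundle has no non-zero section if and only if its slopes are negative. If its slopes are $\le0$, its sections form a finite dimensional $\Q_p$-space.

A sequence in the rings $B(\bF_i)$ that is bounded for every $\rho$ has a limit in the ring $B$ of the ultraproduct, and this limit respects norms. Indeed, comparing with a larger and a smaller $\rho$ shows that the sequence is uniformly approximated by sums over $|j|\le m$, and for those one takes limits of coefficients.

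Let $\theta:B(\bF)\to\bF^\sharp$ be Fontaine's map, and let $\xi$ generate its kernel in $W(\cO_\bF)$. Each $b\in B(\bF)$ has expansions
\begin{equation}\label{eq:expand}
b=\sum_{j\le m}[c_j]\xi^j+\xi^{m+1}b',\qquad
|c_j|\le p^j|b|_1,\quad |b'|_1\le p^{m+1}|b|_1 .
\end{equation}
If all $c_j$ vanish, then $b=0$. For $0<r<1/p$, the {\em Gauss norm} $\max_j|c_j|r^j$ of the disc $|\xi|\le r$ is multiplicative and independent of the choices \cite[\S5]{Ke2}. It lies between $|\theta b|$ and $|b|_1$, and is compatible with field extensions and with limits. We write $\K(\bF)$ for the completion of the fraction field of $B(\bF)$ in this norm. It contains the function field of $X_\bF$.

\subsection{The Ax--Schanuel theorem}

\begin{theorem}[{\cite[Thm.~A]{BCFN}}]\label{th:AS}
Let $\Omega$ be a field of characteristic zero with finitely many commuting derivations and algebraically closed field of constants $k$. Consider a flat principal $M$-bundle over a smooth irreducible $k$-variety of positive dimension. Suppose that its differential Galois group is $M$, and that the radical of $M$ is unipotent. Then a horizontal $\Omega$-point of the bundle that lies over a generic point has transcendence degree at least $\dim M+1$ over $k$.
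\end{theorem}

The cited theorem is stated for analytic leaves. The form above follows by Seidenberg's embedding theorem. Groups whose radical is unipotent are sparse in the sense required there, because a Zariski dense Lie subalgebra contains the derived algebra and surjects onto the abelianization, which is a vector group.

\section{Limits of Frobenius Lines}\label{sec:limit}

We keep the notation of Theorem~\ref{th:limit}, so $(x,\w)$ is a $\bC$-point of $\P(\E)$.

\subsection{Strategy}

Choose $d$ so that, over a smooth dense open subset of $Y$, the scheme $W$ is cut out by a bundle of forms of degree $d$. Let $\F\subset\Sym^d\E$ be the annihilator of these forms. Thus $W$ is defined by the condition $\w^d\subset\F$.

\begin{proposition}\label{prop:arc}
There are a field $\Omega$ with a $\Q_p$-derivation $\partial$, a generic point $(x',\w')\in W(\Omega)$ with $\partial x'\ne0$, and a subspace $\U$ with $\w'^d\subset\U\subset\F_{x'}$, such that the Grassmannian coordinates of $\U$ in a horizontal basis have transcendence degree at most $1$ over the constants.
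\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:limit}, given the proposition]
We may take $\Omega$ to be algebraically closed. Let $k$ be its field of constants and $Y'$ the Zariski closure of $x'$ over $k$. The horizontal basis $f$ lies in a reduction of the frame bundle over $Y'$ to the monodromy group. Let $k_1$ be the field of definition over $k$ of $f^{-1}\U$. By Theorem~\ref{th:AS}, $(x',f)$ has transcendence degree at least $\dim M$ over $k_1$.

It follows that the $k_1$-variety of those $(y,f')$ in the reduction with $f'f^{-1}\U\subset\F_y$ has dimension at least $\dim M$ at $(x',f)$. Its fiber over $x'$ has dimension at least $\dim M-\dim Y'$ there. That fiber consists of elements $\gamma$ with $\gamma\U\subset\F_{x'}$, and these satisfy $\gamma\w'\in W$.
\end{proof}

We first dispose of one case of the proposition. Suppose that some non-zero tangent vector of $Y$ at $x$ has a horizontal lift tangent to $W$ at $(x,\w)$. Then the function field of $W$ has a derivation with $\partial x\ne0$ for which $\w$ is horizontal, and we take $\U=\w^d$.

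We therefore assume that there is no such vector, and call this assumption {\em transversality}. It gives constants $\e_0,c_0>0$, with $\e_0<|t_j(x)|$ for all $j$, that have the following property. For every conjugate $(x',\w')$ of $(x,\w)$ and every point $x''$ of $Y$ with $|x''-x'|\le\e_0$, parallel transport from $x'$ to $x''$ converges, and
\begin{equation}\label{eq:transverse}
|x''-x'|\le c_0\dist(\w'^d,\F_{x''}).
\end{equation}
Here and below, nearby fibers are identified by parallel transport.

The proof now splits in two, according to the ramification of the $x_i$. Both parts use sections of bundles on the Fargues--Fontaine curve.

\subsection{Sections attached to Frobenius lines}

Choose $t_{ij}^\flat\in\C_p^\flat$ with $(t_{ij}^\flat)^\sharp=t_j(x_i)$. Let $y_i:R\to W(\cO_{\C_p^\flat})$ be the lift of $x_i$ with $t_j\mapsto[t_{ij}^\flat]$. It commutes with Frobenius. Let $L_i\subset\C_p$ be a finite extension of $\breve\Q_p$ over which $x_i$ is defined.

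\begin{lemma}\label{lem:section}
For almost all $i$, there is $b_i\in\E\otimes_{y_i}B(\C_p^\flat)$ with $\phi b_i=p^{a_i}b_i$ and with the following property. Suppose that $\psi:B(\C_p^\flat)\to K$ and $\iota:L_i\to K$ are continuous $\breve\Q_p$-homomorphisms to a complete field, and that $|\psi y_i-\iota x_i|\le\e_0$. Then $\psi b_i$ spans $\iota\w_i$.
\end{lemma}

\begin{proof}
Let $w\in D\otimes\breve\Q_p$ span the given line and satisfy $\phi w=p^{a_i}w$. Write $t_{ij}^\flat=(p^\flat)^{v_j}\eta_j$, where $v_j=v(t_j(x_i))$ and $\eta_j$ is a unit. Then $\log[\eta_j]\in B^{\phi=p}$. The map $y_i$ extends to the functions on the residue polydisc, so we may put
$$
b_i=\exp\Big(-\sum N_j\log[\eta_j]\Big)w .
$$
The relations $N_j\phi=p\phi N_j$ give $\phi b_i=p^{a_i}b_i$. Extend $\log$ to a homomorphism $K^\times\to K$. The transport of $\psi b_i$ to $\iota x_i$ differs from $\iota(\iota_{x_i}w)$ by the factor $\exp(\log\psi[p^\flat]\cdot\sum v_jN_j)$. This factor fixes $w$, since $Nw=0$.
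\end{proof}

The integers $a_i$ are bounded, so we may assume that they all equal $a$. Scale $b_i$ by a power of $p$ so that $1/p<\|b_i\|\le1$. Put $y=\lim y_i$, $t_j^\flat=\lim t_{ij}^\flat$ and $b=\lim b_i$. Then $b$ is a non-zero section of $\E_y(a)$, where $\E_y$ is the bundle on $X=X_{\bC^\flat}$ defined by $y^\ast\E$.

\subsection{A connected family of conjugates}

The Berkovich spectrum $Z$ of $\bC^\flat\widehat\otimes_{\C_p^\flat}\bC^\flat$ is compact. It is connected because $\C_p^\flat$ is algebraically closed \cite[\S7]{Du}. A point $z\in Z$ gives a complete algebraically closed field $\bF_z$ and two embeddings of $\bC^\flat$ in it. We regard the first as an inclusion and call the second $\tau_z$.

The continuous function
$$
e(z)=\max_j|\tau_zt_j^\flat/t_j^\flat-1|
$$
vanishes at the diagonal point $z_0$. It is not identically zero. Indeed, as $x\notin S(\C_p)$, some $t_j^\flat$ is not in $\C_p^\flat$, and such an element is conjugate over $\C_p^\flat$ to its small translates.

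For small $\e_1>0$, let $Z_0$ be the connected component of $z_0$ in $\{e\le\e_1\}$. Since $Z$ is compact and connected, $Z_0$ meets $\{e=\e_1\}$. So $e(Z_0)=[0,\e_1]$. Take $\e_1$ so small that, for $z\in Z_0$ and $1\le\rho\le p$, we have $|\tau_zy-y|_\rho\le\e_0$ and parallel transport from $\tau_zy$ to $y$ converges uniformly. Transport commutes with Frobenius. It therefore identifies $\E_{\tau_zy}$ with $\E_y$ on $X_{\bF_z}$.

If $\tau_zx=x$, then each $\tau_zt_j^\flat/t_j^\flat$ lies in $\Z_p(1)$. This allows only countably many values of $e(z)$. We can thus fix $z_1\in Z_0$ and $\e\in p^\Q$ with
\begin{equation}\label{eq:eps}
\e<|\tau_{z_1}x-x|\le\e_0 .
\end{equation}

Let $\pi_i$ be a uniformizer of $L_i$, with Eisenstein polynomial $h_i$. Choose $\gamma_i:R\to\breve\Z_p[[u]]$ with $\gamma_i(\pi_i)=x_i$. Then $\xi_i=h_i([\pi_i^\flat])$ generates $\ker\theta$, and
\begin{equation}\label{eq:cong}
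y_i\equiv\gamma_i([\pi_i^\flat])\pmod{\xi_i}.
\end{equation}
For $\e'\le\e$ in $p^\Q$, let $\mathbb D_i(\e')$ be the largest closed disc about $\pi_i$, of radius at most $|\pi_i|$, on which $|\gamma_i(u)-x_i|\le\e'$. Let $r_i(\e')$ be the maximum of $|h_i|$ on this disc. The two cases are $\lim r_i(\e)=0$ and $\lim r_i(\e)>0$.

\subsection{The deeply ramified case}

Suppose that $\lim r_i(\e)=0$. Fix $\e'\le\e$ and write $r_i=r_i(\e')$. For almost all $i$ we have $r_i<|p|$. The disc $\mathbb D_i(\e')$ then has radius less than $|\pi_i|$, so the maximum of $|\gamma_i(u)-x_i|$ on it is exactly $\e'$.

Let $u\in\C_p$ lie in the disc. Write $u=(\pi_i^\flat\eta)^\sharp$, with $\eta$ a principal unit. The field $\C_p^\flat$ is the completed algebraic closure of $\overline{\mathbb F}_p((\pi_i^\flat))$. So it has an isometric $\overline{\mathbb F}_p$-endomorphism that multiplies $(\pi_i^\flat)^q$ by $\eta^q$ for all $q\in\Q$. Composing the induced endomorphism of $B(\C_p^\flat)$ with $\theta$ gives a map $\psi_u:B(\C_p^\flat)\to\C_p$. By construction and by \eqref{eq:cong}, it satisfies
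$$
\psi_u(\xi_i)=h_i(u),\qquad|\psi_uy_i-\gamma_i(u)|\le r_i,\qquad
|\psi_u[c]-c^\sharp|<|c|\quad(c\neq0).
$$

Expand $b_i$ in powers of $\xi_i$ as in \eqref{eq:expand}, with coefficient vectors $c_{ij}$. Since $b\ne0$, there is $m$ with $\lim|c_{im}|>0$. Choose $\lambda_i,\mu_i\in\C_p^\flat$ with $|\lambda_i|=r_i$ and $|\mu_i|=\max_{j\le m}|c_{ij}|r_i^j$. Define a non-zero vector of polynomials over $\bC$ by
$$
q(s)=\sum_{j\le m}\lim_i\,(c_{ij}\lambda_i^j/\mu_i)^\sharp\,s^j .
$$
Let $\Gamma$ be the closure of its image in projective space. It is a point or a curve. Up to a scalar and a rescaling of $s$, the polynomial $q$ is determined by the set of $j$ for which its coefficient is non-zero. So only finitely many $\Gamma$ occur as $\e'$ varies.

By avoiding finitely many residue classes of the disc, choose $u_i\in\mathbb D_i(\e')$ with
$$
|\gamma_i(u_i)-x_i|=\e',\qquad
\Big|\sum_{j\le m}c_{ij}^\sharp h_i(u_i)^j\Big|=|\mu_i| .
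$$
The limit of the $\psi_{u_i}$ on Witt vectors kills $\lim\xi_i$. It therefore equals $\sigma\circ\theta$ for an isometric embedding $\sigma:\bC\to\bC$. We have $\lim\psi_{u_i}y_i=\sigma x$, and this point is at distance $\e'$ from $x$.

The remainder in \eqref{eq:expand} contributes $O(r_i^{m+1})=o(|\mu_i|)$ to $\psi_{u_i}b_i$. Hence $\lim\psi_{u_i}(b_i/[\mu_i])$ is a non-zero value of the polynomial $\sigma q$. By Lemma~\ref{lem:section}, it spans $\w$.

Choose an embedding $\sigma'$ of $\bC$ in a larger complete field such that $\sigma'\sigma$ is the inclusion. Then $\sigma'(x,\w)$ is a conjugate $(x',\w')$ of $(x,\w)$ with $|x'-x|=\e'$, and the transport of $\w'$ to $x$ lies on $\Gamma$.

Now let $\e'$ vary, and work in one large complete algebraically closed field $k$. For some $\Gamma$, the analytic set
$$
\{(x',\w')\in W:|x'-x|\le\e,\ \w'\in\Gamma\}
$$
contains conjugates of $(x,\w)$ at infinitely many distances from $x$. It is closed in the product of a closed polydisc and $\Gamma$, so it has finitely many components. Hence it contains a formal arc, centered at one of these conjugates, along which $x'$ is not constant. The arc is a generic point of $W$ over $k((s))$, because its center is generic. This proves Proposition~\ref{prop:arc} in this case, with $\U=\w'^d$.

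\subsection{The remaining case}

Suppose that $\lim r_i(\e)>0$. Fix $r>0$ smaller than this limit and than $\e$, and form the fields $\K(\bF)$ of Section~\ref{sec:FF} with this $r$. Put $\K=\K(\bC^\flat)$.

In $\K(\C_p^\flat)$ we have $|h_i([\pi_i^\flat])|=r$. So, for almost all $i$, the element $[\pi_i^\flat]$ lies in the Galois conjugate of $\mathbb D_i(\e)$ centered at the nearest root of $h_i$. By \eqref{eq:cong}, there is an embedding $\iota_i$ of $L_i$ in an algebraic closure of $\K(\C_p^\flat)$ with $|\iota_ix_i-y_i|\le\e$. In the limit we get a conjugate $(x',\w')$ of $(x,\w)$ such that
$$
|x'-y|\le\e\quad\text{and $\w'$ is spanned by $b$.}
$$
By \eqref{eq:transverse}, $x'$ is the only point of $Y$ within $\e$ of $y$, over any extension of $\K$, at which $b^d\in\F$. Thus $x'$ is defined over $\K$.

For a bundle $\V$ on $X$, write $\V_\K$ for its generic fiber tensored with $\K$. We identify $(\E_y)_\K$ with $\E_{x'}$. Let $\U$ be the largest subbundle of $\Sym^d\E_y$ with $\U_\K\subset\F_{x'}$. Its fiber contains $\w'^d$.

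A {\em marking} is a finite list $s=(\U_0,\U_1,\dots)$ of subbundles $\U_j\subset\T_j$ of tensor constructions on $\E_y$, with $\U_0=\U$. Let $K(s)\subset\K$ be the field generated over $\Q_p$ by $x'$ and the Grassmannian coordinates of the subspaces $(\U_j)_\K$, in algebraic frames at $x'$. Put
$$
\cH(s)=\bigoplus_j\Hom(\U_j,\T_j/\U_j).
$$
Covariant differentiation is a map $\Der_{\Q_p}(K(s),\K)\to\cH(s)_\K$. It is injective. Indeed, a derivation in its kernel makes $\U\subset\F$ horizontal. It then kills $x'$ by transversality, and so kills $K(s)$. We identify derivations with their images.

Let $\D(s)$ be the largest subbundle of $\cH(s)$ whose fiber consists of derivations. Let $\A(s)$ be the part of positive slope in the Harder--Narasimhan filtration of $\D(s)$.

\begin{lemma}\label{lem:positive}
For every marking $s$, the bundle $\A(s)$ is non-zero.
\end{lemma}

\begin{proof}
For each $j$, choose a section $\sigma_j$ of a twisted exterior power of $\T_j$ that vanishes nowhere and spans $\det\U_j$. Put $\sigma=(\sigma_j)$. Let $Q$ be the space of tuples $\beta$ of sections of the same bundles such that $\beta$ modulo $\sigma$ is the covariant derivative of $\sigma$ along a derivation. Reduction modulo $\sigma$ maps $Q$ to $H^0(X,\D(s))$, with finite dimensional kernel. So if $\A(s)=0$, then $Q$ is finite dimensional over $\Q_p$, and its elements have only countably many norms. We show that every positive real number is such a norm.

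For $z\in Z_0$, put $\delta(z)=\|\tau_z\sigma-\sigma\|$. This function is continuous, and $\delta(z_0)=0$. In $\K(\bF_z)$ we have $|\tau_zx'-x'|\le\e_0$ and $\tau_z\U_\K\subset\F_{\tau_zx'}$. Since $\w'^d\subset\U_\K$, the inequality \eqref{eq:transverse} gives a constant $c$ with
\begin{equation}\label{eq:lip}
|\tau_zx'-x'|\le c\,\delta(z).
\end{equation}
By \eqref{eq:eps}, the Gauss norm of $\tau_{z_1}y-y$ exceeds $\e$. Hence $\tau_{z_1}x'\ne x'$, and $\delta(z_1)>0$. As $Z_0$ is connected, $\delta$ takes all small positive values.

Given $\alpha>0$, choose for each large $k$ an embedding $\tau_k=\tau_z$ with $\delta(z)=\alpha p^{-k}$. Over the ultraproduct of the corresponding fields, put
$$
\beta=\lim\,(\tau_k\sigma-\sigma)/p^k .
$$
It has norm $\alpha$. By \eqref{eq:lip}, the formula $f\mapsto\lim(\tau_kf-f)/p^k$ defines a derivation of $K(s)$. The covariant derivative of $\sigma$ along it is $\beta$, modulo $\sigma$.

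Choose a small field $\bF_0\subset\bC^\flat$ over which $y$ and $\sigma$ are defined, and such that $x'$ is defined over $\K(\bF_0)$. The linear condition defining $Q$ is then defined over $\K(\bF_0)$. The section $\beta$ is defined over a small extension of $\bF_0$. By Section~\ref{sec:ultra}, we can embed this extension in $\bC^\flat$ over $\bF_0$. This gives an element of $Q$ of norm $\alpha$.
\end{proof}

Call $s$ {\em rigid} if no non-zero global section of $\D(s)$ kills $x'$.

\begin{lemma}\label{lem:rigid}
The marking $(\U)$ is rigid. A rigid marking $s$ stays rigid when one appends either of the following:
\begin{enumerate}
\item[(a)] a subbundle whose fiber is defined over $K(s)$;
\item[(b)] the inverse image of $\A(s)$ in $\bigoplus\End\T_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
A section of $\D((\U))$ that kills $x'$ is a map $\U\to\Sym^d\E_y/\U$ whose fiber lands in $\F_{x'}/\U_\K$. It vanishes by the maximality of $\U$.

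In (a) and (b), a section that kills $x'$ also kills $K(s)$, since $s$ is rigid. This settles (a). In (b), both the quotient $\cH(s)_\K$ of $\bigoplus\End(\T_j)_\K$ and its subspace of derivations are defined over $K(s)$. So the last component of the section is a map $\A(s)\to\D(s)/\A(s)$. The source has positive slopes and the target has none, so this map is zero.
\end{proof}

Choose a rigid marking $s_0$ for which the positive integer $\deg\A(s_0)$ is least. Put $\A=\A(s_0)$.

\begin{lemma}\label{lem:minimal}
If a rigid marking $s$ extends $s_0$, the projection $\A(s)\to\A$ is an isomorphism.
\end{lemma}

\begin{proof}
By rigidity, the kernel has no sections. So it has negative degree unless it is zero. The cokernel is a quotient of $\A$, so it has positive degree unless it is zero. Since $\deg\A(s)\ge\deg\A$, both vanish.
\end{proof}

Define $s_{m+1}$ from $s_m$ by operation (b), and put $K_\infty=\bigcup K(s_m)$. The space of derivations $\A(s_m)_\K$ is defined over $K(s_{m+1})$. By Lemma~\ref{lem:minimal}, these spaces fit together into a finite dimensional $K_\infty$-space $\N$ of derivations of $K_\infty$ into itself. Some element of $\N$ does not kill $x'$, because $\A$ has a non-zero section and $s_0$ is rigid.

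Let $\Omega$ be the function field over $K_\infty$ of the space of bases of $\E_{x'}$. Extend derivations to $\Omega$ by making the tautological basis horizontal. Let $\N'$ be the $\Omega$-span of all iterated brackets of elements of $\N$, and let $k$ be its field of constants. Let $f_1,f_2,\dots$ be the affine Pl\"ucker coordinates of $\U$ in the horizontal basis. Number them so that the differentials of $f_1,\dots,f_q$ on $\N'$ form a basis of the span of all the $df_j$.

\begin{lemma}\label{lem:algebraic}
The field $k(f_1,f_2,\dots)$ is algebraic over $k(f_1,\dots,f_q)$.
\end{lemma}

\begin{proof}
Let $\cL=\det\U$, a line subbundle of an exterior power $\T$ of $\Sym^d\E_y$. Fix $e\ge1$. Let $J_j\subset(\Sym^e\T)_\K$ be spanned by the covariant derivatives of $\cL^e$ along $\N$ of order at most $j$.

We claim that $J_j$ is the fiber of a subbundle $\V_j$, and that there are generically surjective maps
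\begin{equation}\label{eq:higgs}
\A\otimes(\V_j/\V_{j-1})\to\V_{j+1}/\V_j .
\end{equation}
Take $\V_{-1}=0$ and $\V_0=\cL^e$. Suppose that $\V_j$ exists. Its fiber is defined over some $K(s_m)$. Apply Lemmas~\ref{lem:rigid}(a) and~\ref{lem:minimal} to the marking $(s_m,\V_j)$. They show that covariant differentiation along $\N$ is the fiber of a map of bundles $\A\to\Hom(\V_j,\Sym^e\T/\V_j)$. Saturating its image defines $\V_{j+1}$, and the claim follows.

Let $\lambda>0$ be the least slope of $\A$, and let $\mu$ be the greatest slope of $\T$. By \eqref{eq:higgs}, the slopes of $\V_j/\V_{j-1}$ are at least $e\deg\cL+j\lambda$. The slope of $\V_\infty=\bigcup\V_j$ is at most $e\mu$. So the mean of $j$, weighted by the ranks of the $\V_j/\V_{j-1}$, is at most $ce$ for an integer $c\geq 1$ independent of $e$. Therefore
$$
\dim J_\infty\le2\dim J_{2ce}.
$$

Choose $\partial_1,\dots,\partial_q\in\N'$ dual to $df_1,\dots,df_q$. Let $\N''\subset\N'$ be the common kernel of these differentials. It contains all $[\partial_i,\partial_j]$ and $[\partial_i,\N'']$. So the $\partial_i$ preserve the field killed by $\N''$ and commute on it. That field contains every $f_j$. Hence $\dim J_j\le\binom{j+q}{q}$, and $\dim J_\infty=O(e^q)$.

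Finally, $J_\infty$ is the smallest horizontal subspace containing $\cL^e$. Its dimension is therefore that of the $k$-span of the monomials of degree at most $e$ in the $f_j$. So these functions have transcendence degree at most $q$ over $k$. As $f_1,\dots,f_q$ are algebraically independent over $k$, the lemma follows.
\end{proof}

The space $\N'$ is spanned by $\N''$ and the $\partial_i$. So it contains a derivation $\partial$ that does not kill $x'$ and that kills all but at most one of $f_1,\dots,f_q$. By Lemma~\ref{lem:algebraic}, the $f_j$ have transcendence degree at most $1$ over the constants of $\partial$. This completes the proof of Proposition~\ref{prop:arc}, and of Theorem~\ref{th:limit}. \qed

\section{The Ceresa Extension}\label{sec:ceresa}

Let $\p$ be the Lie algebra of the unipotent fundamental group of a curve, modulo the third term of its lower central series. It is an extension of $H$ by $\Lambda^2H/\vartheta$, where $\vartheta$ is the symplectic element. An element $\tau$ of $\Lambda^3H(-1)$ acts on $\p$ by $u\mapsto u+\iota_u\tau$, where $\iota_u$ is contraction. The inner automorphisms correspond to $\vartheta\wedge H$. In $\Out\p$, the geometric and arithmetic monodromy groups of $\M_g$ are $\Sp(H)\ltimes V$ and
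$$
G=\GSp(H)\ltimes V .
$$
Let $P=G/\GSp(H)$. It is the fiber over $1$ in an extension of $G$-modules
$$
0\to V\to E\to\mathbf 1\to0 .
$$
By the un-pointed Harris--Pulte theorem of \cite[\S10.5]{HM}, the class of the resulting Galois extension is $\frac12\nu_p(C)$.

We use the same letters for the other realizations of these objects. Cover $\Mbar_g\otimes\Z_p$ by finitely many \'etale charts. The following is our input from $p$-adic Hodge theory.

\begin{theorem}[Faltings]\label{th:comparison}
The canonical extensions of the de Rham realizations of $H$ and $E$ are crystals on these charts, compatibly with changes of chart. The \'etale local systems $H$ and $E$ are de Rham, and $D_\dR$ takes them to these filtered connections. Their fibers at $x\in S(\Zbar_p)$ outside the boundary are semistable, with the $(\phi,N)$-structure of Section~\ref{sec:crystals}.
\end{theorem}

This is the comparison theorem for proper log smooth morphisms \cite[\S VI]{F1}, \cite[\S5]{F2}; see also \cite{Be} for the fibers. One applies it to $\Mbar_{g,3}\to\Mbar_{g,1}$, whose open fiber over $(C,\xi)$ is the configuration space of two points on $C-\xi$. By \cite[\S3]{DG} and duality, the group $H^2(2)$ of that space is $I/I^3$, where $I$ is the augmentation ideal of the fundamental group of $C$. The extension $E$ is obtained from $I/I^3$ by linear algebra. Marked points exist locally on $\Mbar_g$.

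The Hodge filtrations extend to the boundary as subbundles. For a Lagrangian $\Phi\subset H$, let $F^0_\Phi\subset V$ be the image of $\Lambda^2\Phi\wedge H$. Let $\Fl$ be the variety of affine subspaces $w+F^0_\Phi$ of $P$, embedded in a Grassmannian of $E$. It is homogeneous under $\Sp(H)\ltimes V$. At every point $x$ of a chart, the Hodge filtration gives a point $F^0_x$ of $\Fl$.

A vector is {\em fixed} by $(\varphi,N)$ if it is fixed by $\varphi$ and killed by $N$.

\begin{lemma}\label{lem:w}
At $x\in S(\Zbar_p)$ outside the boundary, $(\varphi,N)$ fixes no non-zero vector of $V_x$ and exactly one point $w(x)$ of $P_x$. If $\nu_p$ vanishes at $x$, then $w(x)\in F^0_x$.
\end{lemma}

\begin{proof}
The weight--monodromy theorem holds for $H$ \cite{CI}, and so for $V$, which has weight $-1$. Thus $\ker N$ has negative Frobenius weights, and $N$ maps weight $0$ isomorphically onto weight $-2$. Take a point of $P_x$ of weight $0$, and correct it by a vector of weight $0$ so that $N$ kills it. Its image under $\varphi-1$ has weight $0$ and lies in $\ker N$, so it is zero. If $\nu_p$ vanishes, a Galois invariant point of $P$ gives a fixed point that lies in $F^0_x$.
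\end{proof}

Let $Y$ be a smooth subvariety of the interior of $S\otimes\Q_p$, and let $\g_Y$ be its geometric monodromy Lie algebra. Define horizontal subbundles
$$
E_Y=\{e\in E:\g_Ye\subset\g_Y\cap V\},\qquad
P_Y=E_Y\cap P,\qquad V_Y=E_Y\cap V .
$$
Since $\g_Y/(\g_Y\cap V)$ is semisimple, $P_Y$ is not empty and $V_Y=(\g_Y\cap V)+V^{\g_Y}$. Both summands are Hodge substructures of $V$ \cite{An}.

\begin{lemma}\label{lem:stable}
At each $\Zbar_p$-point of $Y$, the subspace $E_Y$ is stable under $(\varphi,N)$, and $V/V_Y$ has no non-zero fixed vector.
\end{lemma}

\begin{proof}
Pass to a finite \'etale cover with connected monodromy. The \'etale counterparts $V'\subset E'$ of $\g_Y\cap V\subset E_Y$ are local subsystems of $E$. They are de Rham, so $D_\dR$ turns them into horizontal subbundles of the same ranks, compatibly with passage to fibers \cite{LZ}.

As $E'/V'$ is geometrically constant, $\g_Y$ maps $D_\dR(E')$ into $D_\dR(V')$. As $D_\dR(E')$ meets $P$, this implies $\g_Y\cap V\subset D_\dR(V')$. Comparing ranks gives equality, and then $D_\dR(E')=E_Y$. This proves stability.

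The polarization is non-degenerate on the Hodge substructure $V_Y$. So $V/V_Y$ is a summand of $V$, and Lemma~\ref{lem:w} applies.
\end{proof}

\section{Topological Computations}\label{sec:top}

From here on $g$ is large, and the constants implied by $O$ and $\gg$ are absolute. For a subspace $V'\subset V$, put
$$
c(V')=\min_\Phi\dim V/(V'+F^0_\Phi).
$$
The minimum is attained for general $\Phi$.

Fix a boundary stratum of $\Mbar_g$, possibly $\M_g$ itself. It corresponds to a decomposition of a closed surface into pieces $\Sigma_v$ of genus $g_v$, each with $O(g)$ boundary components. Let $\Sigma_1$ have the largest genus. Let $A\subset H$ be the span of the vanishing cycles. Let $H_v\subset H$ be the homology of a subsurface of $\Sigma_v$ of genus $g_v$ with one boundary component. Then $A^\perp=A\oplus\bigoplus H_v$.

Call the stratum {\em shallow} if $g-g_1\le\sqrt g$. In that case, let $G_1,V_1,E_1,P_1$ be the objects of Section~\ref{sec:ceresa} in genus $g_1$, and let $\pr:V\to V_1$ be induced by the orthogonal projection $H\to H_1$. The kernel of $\pr$ has dimension $O(g^{5/2})$. For other strata, take $G_1$ and $V_1$ to be trivial.

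Let $G^\geo\subset G\times G_1$ be the Zariski closure of the group generated by the Dehn twists supported in the pieces. It is generated by unipotent elements, so it is connected and has no characters. Put $V^\geo=G^\geo\cap(V\times V_1)$.

\begin{lemma}\label{lem:johnson}
If $(\tau,\tau_1)\in V^\geo$, then $\tau_1=\pr\tau$. Viewed as a subspace of $V$, the space $V^\geo$ has a subspace of codimension $O(g^2)$ that lies in the image of $\sum_v\Lambda^3(H_v+A)$.
\end{lemma}

\begin{proof}
Let $\p_v\subset\p$ be the subalgebra coming from $\Sigma_v$. The twists preserve, up to inner automorphisms, each $\p_v$ and each vanishing cycle. On $\p_1$, they also commute with the map that collapses the complement of the chosen subsurface of genus $g_1$. These conditions define an algebraic subgroup, so they hold on $G^\geo$. The last of them gives $\tau_1=\pr\tau$.

Lift $\tau$ to $\Lambda^3H$. For a vanishing cycle $a$, we get $\iota_a\tau\in a\wedge H+\langle\vartheta\rangle$. So $O(g^2)$ linear conditions ensure that $\iota_a\tau=0$ for all $a\in A$, that is, $\tau\in\Lambda^3A^\perp$.

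For each $v$ with $g_v>0$, there is $h\in H$ such that $\iota_u\tau\in u\wedge h+\p_v\cap[\p,\p]$ for all $u\in H_v$. The space $\p_v\cap[\p,\p]$ contains the image of $\Lambda^2(H_v+A)$ with codimension $O(g)$. So $O(g\,g_v)$ conditions ensure that $\iota_u\tau\in\Lambda^2(H_v+A)$ for all $u\in H_v$. Summing over $v$ gives $O(g^2)$ conditions, and together they place $\tau$ in $\sum\Lambda^3(H_v+A)$.
\end{proof}

\begin{lemma}\label{lem:deep}
If the stratum is not shallow, then $c(V^\geo)\gg g^{9/4}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:johnson}, it suffices to find, for general $\Phi$, a subspace of $\Lambda^3H$ of dimension $\gg g^{9/4}$ that is orthogonal to $\Lambda^2\Phi\wedge H$ and to every $\Lambda^3(H_v+A)$. Note that $\Lambda^2\Phi\wedge H$ is isotropic. Also, $\dim(U\wedge\Lambda^2\Phi)=\binom g2\dim U$ when $\dim U\le g$ and $\Phi$ is general.

If $\dim A\ge g^{1/4}$, take $A\wedge\Lambda^2\Phi$.

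Otherwise, the pieces can be divided into two groups, each of total genus at least $\sqrt g/2$. To do so, let one group be $\Sigma_1$ if $g_1\ge g/3$; if not, collect pieces until their total genus reaches $g/3$. Thus $\bigoplus H_v=H'\oplus H''$, where $u=\dim H''$ lies between $\sqrt g$ and $g$. The space $H''\wedge\Lambda^2\Phi$ is orthogonal to $\Lambda^3(H'+A)$. The part of it orthogonal to $\Lambda^3(H''+A)$ has dimension at least
$$
u\binom g2-\binom{u+\dim A}3\gg ug^2 . \qedhere
$$
\end{proof}

For shallow strata we use Xiao's inequality \cite{Xi}: the fixed part of the jacobian of a non-isotrivial one-parameter family of curves of genus $g_1$ has dimension at most $(5g_1+1)/6$.

\begin{lemma}\label{lem:xiao}
Suppose that the stratum is shallow. Let $\m$ be the monodromy Lie algebra of a positive dimensional subvariety of $\M_{g_1}$. If $V_1'\subset V_1$ and $\dim\m V_1'=O(g^{5/2})$, then $c(\pr^{-1}V_1')\gg g^3$.
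\end{lemma}

\begin{proof}
The image of $\m$ in $\mathfrak{sp}(H_1)$ is semisimple. By Xiao's inequality, its non-trivial summands in $H_1$ have total dimension at least $(g_1-1)/3$. In such a summand, the zero weight space injects into the sum of the other weight spaces. So the image of $\m$ contains a semisimple element $\zeta$ with integer eigenvalues, of which $a\gg g$ are positive. Extend $\zeta$ by zero to $H$.

Consider the composite
$$
V\xrightarrow{\ \zeta\ }V\longrightarrow\Lambda^3(H/\Phi).
$$
It kills $F^0_\Phi$, and its rank on $\pr^{-1}V_1'$ is $O(g^{5/2})$. If $\Phi$ is stable under $\zeta$ and contains the negative eigenspaces, the composite has rank at least $\binom a3$. The same is then true for general $\Phi$.
\end{proof}

\section{Proof of the Non-density Theorem}

Suppose that Theorem~\ref{th:main} fails for $T$. Choose a sequence $x_i$ of zeros of $\nu_p$ in $T$, and the ultrafilter, so that every non-empty Zariski open subset of $T$ contains almost all $x_i$. By stable reduction, we may assume that all $x_i$ lie in $S(\Zbar_p)$ for one chart $S$. Let $x=\lim x_i$, and put $n=3g-3$. Apply Section~\ref{sec:top} to the stratum that contains $x$.

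\subsection{Frobenius near the stratum}\label{sec:stratum}

Let $t_1,\dots,t_k$ be the coordinates that vanish at $x$. Refining the chart, we may assume that their zero locus is \'etale over the product $\overline\Delta$ of the moduli stacks of stable pointed curves attached to the pieces. Almost all $x_i$ lie in the tube $|t_1|,\dots,|t_k|<1$, which retracts onto this zero locus. In the shallow case, we pull back $H_1$ and $E_1$ to the tube along the retraction and the map $\overline\Delta\to\Mbar_{g_1}$.

The logarithmic connections along $\overline\Delta$ have monodromy group $G^\geo$. This group has no characters. By Chevalley's theorem, it is the pointwise stabilizer of its space $I$ of invariants in some tensor construction. The space $I$ consists of the horizontal sections along $\overline\Delta$. Since $\overline\Delta$ is smooth and proper over $\Z_p$, GAGA shows that Frobenius acts on $I$, by a linear operator $\varphi_0$. By Dwork's trick in the variables $t_1,\dots,t_k$, these sections extend horizontally to the tube, compatibly with Frobenius. Thus the structure group on the tube reduces to $G^\geo$.

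Let $G_\Delta\subset G\times G_1$ consist of the elements that preserve $I$ and act on it through the Zariski closure of $\langle\varphi_0\rangle$. Put $V_\Delta=G_\Delta\cap(V\times V_1)$. The unipotent part of that closure has dimension at most $1$, so $\dim V_\Delta/V^\geo\le1$.

At $x_i$ we have $\varphi\in G_\Delta$ and $N\in\Lie G^\geo$. Moreover, $N$ is a linear combination of the residues along a stratum of $\overline\Delta$. These residues are horizontal along that stratum. Hence there are finitely many subspaces $\mathfrak n_\alpha\subset\Lie G^\geo$, each of dimension at most $n$, such that each $N$ is $G^\geo$-conjugate to an element of one of them.

\subsection{Shallow strata}

Suppose that the stratum is shallow. Let $x_i^1$ be the images of the $x_i$ in a chart $S_1$ of $\Mbar_{g_1}$. Their limit $x^1$ is not in the boundary.

\begin{proposition}\label{prop:shallow}
On a Berkovich neighborhood of $x^1$, there is a horizontal affine subbundle $P_1'\subset P_1$, with direction $V_1'$, such that $c(\pr^{-1}V_1')\gg g^3$. At almost all $x_i^1$, it is stable under $(\varphi,N)$, and $V_1/V_1'$ has no non-zero fixed vector.
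\end{proposition}

\begin{proof}
If $x^1\in S_1(\C_p)$, take the horizontal section through $w(y)$, for an algebraic point $y$ close to $x^1$. Then $V_1'=0$, and the claims are clear.

Otherwise, let $Y$ be the smooth locus of the Zariski closure of $x^1$ in the interior of $S_1$. Extend $P_Y\subset P_1$ by parallel transport to a neighborhood of $x^1$, and call the result $P_1'$. There are algebraic points $y_i$ of $Y$ with $|y_i-x_i^1|\to0$. So the assertions about $(\varphi,N)$ follow from Lemma~\ref{lem:stable}. It remains to estimate $c(\pr^{-1}V_Y)$. We do this by applying Theorem~\ref{th:limit} to certain Chow forms.

Let $K$ be the kernel of the surjection $G^\geo\to\Sp(H_1)\ltimes V_1$. It is connected, as the target is simply connected. It is normal in $G^\geo$, whose radical is unipotent, so it has no characters. By Lemma~\ref{lem:johnson}, it has dimension $O(g^{5/2})$.

In the fiber at $x_i$, let $\mathcal C_i$ be the closure in the Grassmannian of
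$$
K\cdot\{w(x_i)+F^0_\Phi:\Phi\text{ Lagrangian}\}.
$$
By Lemma~\ref{lem:w}, it contains $F^0_{x_i}$. It comes from a subvariety of the Grassmannian of $D$ that is stable under $\phi$ and $N$. These varieties lie in a bounded family. So we may assume that they all have the same degree and the same dimension $d_0=O(g^{5/2})$. Their Chow forms are then Frobenius lines in $\T^K$, for one tensor construction $\T$ on $E$.

The space $\T^K$ is a representation of $\Sp(H_1)\ltimes V_1$. The regular representation of this group is $\cO(\Sp(H_1))\otimes\cO(P_1)$. So $\T^K$ embeds in a tensor construction $\T_1$ on $H_1$ and $E_1$. Let $D_0$ be the dual of the space of horizontal maps $\T^K\to\T_1$ along $\overline\Delta$. Frobenius acts on it, as it does on $I$. Evaluation is an embedding of crystals
$$
\T^K\hookrightarrow D_0\otimes\T_1,
$$
and the target is pulled back from $S_1$. The Chow forms thus give Frobenius lines $\w_i$ at the points $x_i^1$, in the crystal $(D_0\otimes\T_1)\oplus H_1\oplus E_1$ on $S_1$.

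Let $W$ be the Zariski closure of their limit. The limit has the following property, with $\tilde x=x$:
\begin{quote}
$(\ast)$ at some point $\tilde x$ of the open stratum above the base point, the line is the Chow form of a $d_0$-cycle that passes through $F^0_{\tilde x}$.
\end{quote}
The property is constructible, so it holds on a dense open subset of $W$.

Take $(x',\w')$, $Y'$ and $M$ as in Theorem~\ref{th:limit}. The line $\gamma\w'$ satisfies $(\ast)$ for $\gamma$ in a subset of $M$ of codimension at most $n$. The point $\tilde x$ varies in at most $n$ dimensions. So a single $\tilde x$ serves for a subset of codimension at most $2n$. If $\widetilde M\subset G^\geo$ is the inverse image of $M$, it follows that
$$
\dim\widetilde M\cdot F^0_{\tilde x}\le d_0+2n=O(g^{5/2}).
$$

The stabilizer of $F^0_{\tilde x}$ in $V$ is $F^0V$. By this and Lemma~\ref{lem:johnson}, $\widetilde M\cap V^\geo$ has a subspace of codimension $O(g^{5/2})$ that comes from $F^0\cap\Lambda^3A^\perp(-1)$. The map $A^\perp\to H_1$ respects Hodge filtrations, so $\pr$ sends this subspace into $F^0V_1$.

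Put $\m=\Lie M$. The image of $\widetilde M\cap V^\geo$ in $\m\cap V_1$ has codimension at most $\dim\Sp(H)$. So $\m\cap F^0V_1$ has codimension $O(g^{5/2})$ in $\m\cap V_1$. But $\m\cap V_1$ is a Hodge structure of weight $-1$ \cite{An}, so $F^0$ is half of it. Therefore
$$
\dim(\m\cap V_1)=O(g^{5/2}).
$$

Since $Y'$ passes through a generic point of $Y$, it is a generic member of a family of subvarieties that dominates $Y$. The homotopy exact sequence of this family shows that $\m$ is an ideal of $\g_Y$. Hence $\m V_Y=\m(\g_Y\cap V_1)\subset\m\cap V_1$. Lemma~\ref{lem:xiao} now gives the estimate.
\end{proof}

\subsection{Analytic equations for the zeros}

In the shallow case, let $G'$ be the stabilizer of $P_1'$ in $G_\Delta$. Otherwise put $G'=G_\Delta$ and $V_1'=0$. Let $V'=G'\cap V_\Delta$. It acts on $P$ by translations, through its image in $V$. By Lemma~\ref{lem:deep} or Proposition~\ref{prop:shallow}, that image satisfies
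\begin{equation}\label{eq:many}
c(V')\gg g^{9/4}.
\end{equation}
On an affinoid neighborhood $U$ of $x$, the connection preserves a reduction of the structure group to $G'\cap G^\geo$. Almost all $x_i$ lie in $U$.

Let $\chi$ be the similitude character. Let $\Pi\subset P$ be the set of points fixed by some pair $(\varphi,N)\in G'\times\Lie G'$ with the following properties:
\begin{enumerate}
\item[(i)] $N$ is $G_\Delta$-conjugate to an element of some $\mathfrak n_\alpha$;
\item[(ii)] $\varphi N\varphi^{-1}=\chi(\varphi)N$;
\item[(iii)] the pair fixes no non-zero vector of $V$, $V_1$ or $V_1/V_1'$.
\end{enumerate}
The set $\Pi$ is constructible and $G'$-invariant. For almost all $i$, it contains $w(x_i)$.

\begin{lemma}\label{lem:small}
We have $\dim\Pi/V'=O(g^2)$.
\end{lemma}

\begin{proof}
We first bound the image of $\Pi$ in $P/V_\Delta$. The group $G_\Delta/V_\Delta$ has dimension $O(g^2)$. So, at the cost of $O(g^2)$ parameters, we may fix $N\in\mathfrak n_\alpha$ and fix $\varphi$ modulo $V_\Delta$.

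Suppose that $(\varphi,N)$ fixes $w$, and that $(u\varphi,N)$ also satisfies (ii) and (iii), where $u\in V_\Delta$. By (ii), $Nu=0$. By (iii), $1-\varphi$ is invertible on $V_\Delta\cap\ker N$, so $u=(1-\varphi)u'$ for some $u'$ in that space. The unique fixed point of $(u\varphi,N)$ is then $w+u'$. Thus the image of $\Pi$ in $P/V_\Delta$ has dimension $O(g^2)$.

Now fix $w$ modulo $V_\Delta$, and fix $(\varphi,N)$ modulo $V'$. This again costs $O(g^2)$ parameters. Two corresponding points of $P/V'$ differ by a fixed vector in the quotient of the image of $V_\Delta$ in $V$ by the image of $V'$. Up to a space of dimension at most $1$, this quotient is $V_\Delta/V'$. The latter embeds in $V_1/V_1'$, so by (iii) it has no non-zero fixed vector.
\end{proof}

Let $\mathcal X\subset\Fl$ be the Zariski closure of the set of affine subspaces that meet $\Pi$. Over a given $\Phi$, that set is the image of $\Pi$ in $P/F^0_\Phi$. By \eqref{eq:many} and Lemma~\ref{lem:small},
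$$
\operatorname{codim}\mathcal X\ge c(V')-O(g^2)>n
$$
as soon as $g$ is at least an absolute constant $g_0$.

Since $\mathcal X$ is $G'$-invariant, the condition $F^0_y\in\mathcal X$ defines a closed analytic subset of the affinoid $U\cap T$. By Lemma~\ref{lem:w}, it contains almost all $x_i$. So one of its finitely many irreducible components over $\C_p$ is Zariski dense in $T$. Since $\dim T>0$, this component has positive dimension.

Take the formal germ of the component at a smooth point outside the boundary. It is still Zariski dense in $T$. Lift it horizontally to the principal $\Sp(H)\ltimes V$-bundle over $T$. The lift lies in the algebraic subset of those frames that carry $F^0$ into a fixed translate of $\mathcal X$. The group acts transitively on $\Fl$, so this subset has dimension
$$
\dim T+\dim(\Sp(H)\ltimes V)-\operatorname{codim}\mathcal X<\dim(\Sp(H)\ltimes V).
$$
As $T$ has full monodromy, this contradicts Theorem~\ref{th:AS}. Theorem~\ref{th:main} is proved. \qed

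\section{Proof of the Global Theorems}

\begin{proof}[Proof of Theorem~\ref{th:open}]
Let $\Sigma\subset\M_g(\Qbar_\ell)$ consist of the curves $C$ that have a model over a finitely generated subfield $K$ with $\nu_\ell(C)=0$ in $H^1(G_K,V)$. Such a $K$ lies in a finite extension of $\Q_\ell$, and the class vanishes there too. By Theorem~\ref{th:main}, the Zariski closure of $\Sigma$ is a proper subset. It is defined over $\Q$, because $\Sigma$ is stable under all field automorphisms of $\Qbar_\ell$. Let $U_\ell$ be its complement.

Every finitely generated field of characteristic zero embeds in $\Qbar_\ell$. This gives the first assertion. The second follows from \cite[Thm.~2]{HM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:indep}]
Let $\Sigma\subset\M_g(\Qbar)$ consist of the curves with $\rho_C^1$ Zariski dense and $\nu_\ell(C)=0$. All but finitely many of them lie on a positive dimensional component $T$ of the Zariski closure of $\Sigma$.

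The connected geometric monodromy group of $H$ on $T$ is non-trivial, by the Torelli theorem. It is normalized by the Galois image at a smooth point of $T$ that lies in $\Sigma$, and so by $\GSp(H)$. It is therefore $\Sp(H)$. By Theorem~\ref{th:main}, $T$ does not have full monodromy. Since $V$ is irreducible, the connected monodromy group of $E$ on $T$ is a Levi factor of $\Sp(H)\ltimes V$.

Choose a smooth connected variety that maps onto $T$, generically finitely, and on which the monodromy is connected. On it, the geometric invariants of $E$ form a line complementary to $V$, in every realization. In the $\ell'$-adic realization, this line is stable under the arithmetic fundamental group. So $\nu_{\ell'}$ vanishes at every point of $T$.

The rational topological class of the Ceresa normal function is a multiple of the class of $E$, so it also vanishes on this variety. The extension of variations defined by the normal function therefore has a unique invariant line complementary to $V$. By the theorem of the fixed part, this line splits the extension rationally. Hence the normal function is torsion on $T$.
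\end{proof}

\end{document}
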